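\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemme}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{defin}{Definition}[section]
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\e{\varepsilon}
\def\eqdefa{\buildrel\hbox{\footnotesize def}\over =}
\def\dive{\mathop{\rm div}\nolimits}
\def\curl{\mathop{\rm curl}\nolimits}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cS{\mathcal S}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\andf}{\quad\hbox{and}\quad}

\begin{document}

\title[A geometric criterion on the speed for (NS)]
{A geometric criterion on the speed for the life span of solutions of the three dimensional Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

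\begin{abstract}
We prove that a regular solution of the incompressible Navier-Stokes system cannot blow up while its speed~$|u|$ stays at a bounded, scale invariant distance from functions of two variables. The direction of invariance may depend on the point, the scale and the time. Arbitrary bi-Lipschitz coordinates are allowed, and no smallness is required. The theorem contains the criteria of Prodi-Serrin and of Escauriaza-Seregin-\v Sver\'ak, as well as their sum. It implies that at a blow-up time, half a derivative of the speed is unbounded in~$L^2$ in every direction. Examples show that the distance we use controls no critical norm of the velocity. The main tool is a nonlinear Hardy inequality, which leads to a scale invariant energy estimate.
\end{abstract}

\maketitle

\section{Introduction}

This article deals with the life span of regular solutions of the incompressible Navier-Stokes system in~$\R^3$,
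$$
(NS)\quad\left\{
\begin{array}{c}
\partial_t u-\Delta u+u\cdot\nabla u=-\nabla p\\
\dive u=0\andf u_{|t=0}=u_0\,,
\end{array}\right.
$$
where~$-\Delta p=\sum_{i,j}\partial_i\partial_j(u^iu^j)$. Regular means that the solution belongs to every space~$H^s$. We write~$T^\star(u_0)$ for its maximal time of existence. By~\cite{leray}, if~$T^\star(u_0)$ is finite then~$\|u(t)\|_{L^\infty}$ is unbounded near that time.

The system is invariant under the scaling~$u\mapsto\mu u(\mu^2t,\mu x)$, and its solutions satisfy
$$
\|u(t)\|_{L^2}^2+2\int_0^t\|\nabla u(t')\|_{L^2}^2\,dt'=\|u_0\|_{L^2}^2\,.
$$
The scale invariant version of the kinetic energy is
$$
\cM(a)\eqdefa\sup_{x\in\R^3,\ r>0}\ \frac1r\int_{B(x,r)}|a|^2\,dy\,.
$$
No a priori bound on~$\cM(u(t))$ is known. A blow-up for which it stays bounded is said to be of Type~I, and such a blow-up has not been excluded.

In~\cite{cg}, J.-Y. Chemin and I. Gallagher bound~$T^\star(u_0)$ from below by a nonlinear function of the data. They combine a rescaled energy estimate with an estimate on the derivative in one direction. Their work points to a general question. Two dimensional flows are regular whatever their size. Can the size of the solution therefore be replaced, in the criteria for continuation, by some measure of how three dimensional it is? And how little information is needed?

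\medskip

Let us recall what is known. The solution continues after~$T$ if~$u$ belongs to~$L^\sigma([0,T];L^s)$ with~$2/\sigma+3/s=1$. This is the Prodi-Serrin criterion for~$s>3$ (see~\cite{prodi,serrin}), and the theorem of L. Escauriaza, G. Seregin and V. \v Sver\'ak~\cite{ess} for~$s=3$. The latter was extended to Besov spaces in~\cite{gkp}. E. Miller~\cite{miller} treated sums of two Prodi-Serrin classes, and left open the case of~$L^\infty(L^3)+L^2(L^\infty)$.

A second family of results is anisotropic. The condition~$\partial_3u\in L^\sigma([0,T];L^s)$ with~$2/\sigma+3/s=2$ was introduced in~\cite{kz}. It is now known to be sufficient for all~$s>3/2$, see~\cite{cfz} and the recent preprint~\cite{ccz}. For conditions on one component of~$u$ we refer to~\cite{cz,cw,wwz}. In these works the direction is fixed, and the scale invariant conditions have a finite time exponent.

Our criterion holds at the endpoint~$\sigma=\infty$, fixes no direction, and involves only the scalar function~$|u|$.

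\begin{defin}
{\sl A function~$g$ in~$L^2_{\rm loc}(\R^3)$ is cylindrical if~$\partial_eg=0$ for some unit vector~$e$. For~$f$ in~$L^2_{\rm loc}(\R^3)$ and~$q$ in~$[1,\infty[$, we set
$$
\beta_f(x,r)\eqdefa r^{-\frac12}\inf_{g\ \rm cylindrical}\|f-g\|_{L^2(B(x,r))}
$$
and
$$
J_q(f)\eqdefa\Big(\int_0^\infty\!\!\int_{\R^3}\beta_f(x,r)^q\,\frac{dx\,dr}{r^4}\Big)^{\frac1q}.
$$
For~$L\geq1$, we denote by~$\cB_L$ the set of homeomorphisms~$\Psi$ of~$\R^3$ such that~$\Psi$ and~$\Psi^{-1}$ are~$L$-Lipschitz.}
\end{defin}

These numbers are modelled on those of J. Dorronsoro~\cite{dorronsoro} and P. Jones~\cite{jones}. The functional~$J_q$ is invariant under translations and under~$f\mapsto\mu f(\mu\,\cdot)$. Here is the main result.

\begin{theo}\label{main}
{\sl Let~$q$, $L$ and~$K$ be in~$[1,\infty[$. Let~$u$ be a regular solution of~$(NS)$ on a bounded interval~$[0,T[$, and let~$\lambda$ be a nonnegative function in~$L^2([0,T])$. Assume that for almost every~$t$ there is~$\Psi_t$ in~$\cB_L$ such that
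\begin{equation}\label{hyp}
J_q\big((|u(t)|-\lambda(t))_+\circ\Psi_t\big)\leq K\,.
\end{equation}
Then~$T^\star(u_0)>T$. Moreover~$\|u(t)\|_{L^\infty}\leq Ct^{-\frac12}$ on~$]0,T[$, where~$C$ depends only on~$q$, $L$, $K$ and on upper bounds for~$\|\lambda\|_{L^2}$ and~$\cM(u_0)$.}
\end{theo}

This is proved in Section~\ref{secmain}. Only the region where the speed exceeds~$\lambda(t)$ matters. There the speed may be made of curved filaments of any intensity. Nothing is assumed on the direction of~$u$, nor on the dependence of~$\Psi_t$ on time.

To compare~(\ref{hyp}) with classical conditions, let~$\|f\|_{\dot H^{1/2}_e}$ denote the~$L^2$ norm of~$|\xi\cdot e|^{\frac12}\widehat f(\xi)$. This norm involves no regularity in the directions orthogonal to~$e$.

\begin{prop}\label{embed}
{\sl For any unit vector~$e$ and any~$q>3$,
$$
J_2(f)\leq C\|f\|_{\dot H^{1/2}_e}\andf J_q(f)\leq C_q\|f\|_{L^3}\,.
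$$}
\end{prop}

\begin{coro}\label{cor}
{\sl If~$T^\star=T^\star(u_0)$ is finite, then for any~$L\geq1$,
$$
\limsup_{t\to T^\star}\ \inf_{|e|=1,\ \Psi\in\cB_L}\big\||u(t)|\circ\Psi\big\|_{\dot H^{1/2}_e}=\infty\,.
$$
Furthermore~$u$ does not belong to~$L^\infty([0,T^\star];L^3)+L^2([0,T^\star];L^\infty)$.}
\end{coro}

The first assertion follows from Theorem~\ref{main} with~$\lambda=0$. For the second, write~$u=a+b$ and take~$\lambda=\|b\|_{L^\infty}$, so that~$(|u|-\lambda)_+\leq|a|$. This settles the case left open in~\cite{miller} for the velocity. The Prodi-Serrin classes are covered as well: for~$3<s<\infty$, the choice~$\lambda=\|u\|_{L^s}^{\sigma/2}$ gives~$\|(|u|-\lambda)_+\|_{L^3}\leq1$.

\medskip

The value~$q=\infty$ is also allowed if the bound is small. The hypothesis is then needed at one point only.

\begin{theo}\label{local}
{\sl For any~$L\geq1$ there is~$\e_L>0$ with the following property. Let~$u$, $T$ and~$\lambda$ be as in Theorem~{\rm\ref{main}}, without Assumption~{\rm(\ref{hyp})}. Let~$x_0\in\R^3$ and~$r_0>0$. Assume that for almost every~$t$ there is~$\Psi_t$ in~$\cB_L$ with~$\Psi_t(0)=x_0$ such that
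$$
\sup_{0<r\leq r_0}\beta_{(|u(t)|-\lambda(t))_+\circ\Psi_t}(0,r)\leq\e_L\,.
$$
Then~$u$ is bounded on~$]T-r^2,T[\,\times B(x_0,r)$ for some~$r>0$.}
\end{theo}

This is proved in Section~\ref{seclocal}. The threshold does not depend on the size of the solution, unlike those obtained by compactness as in~\cite{krz}.

Both theorems rest on the following inequality.

\begin{prop}\label{hardy}
{\sl There is a constant~$C_0$ such that, if~$f\in H^1(\R^3)$ and~$\beta_f(0,r)\leq\e$ for all~$r>0$, then
\begin{equation}\label{hardyeq}
\int_{\R^3}\frac{|f|^3}{|x|^2}\,dx\leq C_0\,\e\int_{\R^3}\frac{|\nabla f|^2}{|x|}\,dx\,.
\end{equation}
If the hypothesis holds only for~$r\leq r_0$, the same is true after adding~$C(1+\|f\|_{L^3}^3)$ to the right-hand side, where~$C$ depends only on~$\e$, $r_0$ and an upper bound for~$\|f\|_{L^2}$.}
\end{prop}

The left-hand side is cubic and the right-hand side is quadratic, yet~$f$ may be arbitrarily large. The reason is the following. Consider a structure of width~$d$ and amplitude~$m/d$ at the origin. It contributes~$m^3/d^2$ to the left-hand side. Since~$f$ is almost cylindrical, the structure continues outwards over about~$m/\e$ dyadic scales. Each of these scales contributes~$m^2/d^2$ to the weighted Dirichlet integral.

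A variant of~(\ref{hardyeq}), proved with it in Section~\ref{sechardy}, gives the scale invariant energy estimate which is the first step towards Theorem~\ref{main}.

\begin{prop}\label{typeI}
{\sl Under the assumptions of Theorem~{\rm\ref{main}}, $\cM(u(t))$ is bounded on~$[0,T[$. The bound depends only on~$q$, $L$, $K$ and on upper bounds for~$\|\lambda\|_{L^2}$ and~$\cM(u_0)$.}
\end{prop}

This estimate has to come from the equation, because~$J_q(|u|)$ controls no critical norm of~$u$. Recall that~$\|a\|_{\dot B^{-s}_{\infty,\infty}}\eqdefa\sup_{t>0}t^{\frac s2}\|e^{t\Delta}a\|_{L^\infty}$. By a lemma of Y. Meyer~\cite{meyer}, this is the weakest translation invariant norm with its scaling.

\begin{theo}\label{example}
{\sl There is a sequence~$(a_n)$ of smooth, compactly supported, divergence free vector fields such that
$$
\lim_{n\to\infty}\big\||a_n|\big\|_{\dot H^{1/2}_{e_3}}=0\andf
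\lim_{n\to\infty}\ \inf_{|e|=|e'|=1}\|\partial_e(e'\cdot a_n)\|_{\dot B^{-2}_{\infty,\infty}}=\infty\,.
$$}
\end{theo}

Thus~$J_2(|a_n|)$ tends to zero while, in every frame, each component of~$a_n$ and each entry of~$\nabla a_n$ is large in every critical norm. Theorem~\ref{example} and Proposition~\ref{embed} are proved in Section~\ref{secexample}.

\medskip

Let us state the limits of these results. They are continuation criteria, and we do not prove that~(\ref{hyp}) is propagated from the data. They do not contain the Besov criterion of~\cite{gkp} or the anisotropic criteria quoted above. They do not settle the Prodi-Serrin problem for one component. Nor do we reach~$q=\infty$ without smallness, a case which includes the open problem of solutions bounded in~$L^{3,\infty}$.

Several ideas are borrowed. The energy with weight~$1/|x|$ comes from~\cite{ckn}. G. Seregin and V. \v Sver\'ak~\cite{ss} used a monotonicity of the scaled energy, which they derived from a bound on the pressure. That long filaments should prevent blow-up was argued, for the vorticity, by Z. Gruji\'c~\cite{grujic}. Our last step uses the backward uniqueness method of~\cite{ess}, applied at large scales as in~\cite{ab}. What we add is the inequality~(\ref{hardyeq}), the energy estimate it yields, and the Liouville theorem of Section~\ref{secliouville}.

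We write~$A\lesssim B$ for~$A\leq CB$, and~$A\sim B$ if also~$B\lesssim A$. We set~$\jx\eqdefa(1+|x|^2)^{\frac12}$ and~$Q_r(t,x)\eqdefa\,]t-r^2,t[\,\times B(x,r)$. The known results that we use are stated in Appendix~\ref{appsuitable}.

\section{Proof of Proposition~\ref{hardy}}\label{sechardy}

Let~$f$ be in~$H^1(\R^3)$ and~$\e>0$. Set~$B_k\eqdefa B(0,2^k)$ and~$\beta_k\eqdefa\beta_f(0,2^k)$. We use the operators~$\delta_j$ of Appendix~\ref{applp}. They select the length scale~$2^j$, and their kernel is supported in~$B_j$ with~$L^1$ norm at most~$2$. For~$j\leq k$, define
$$
m_{j,k}\eqdefa2^{-\frac k2}\|\delta_jf\|_{L^2(B_k)}\andf
D_k\eqdefa2^{-k}\int_{B_{k+1}}|\nabla f|^2\,dx\,.
$$
With~$\kappa=\kappa(j,k)\eqdefa1+\max(j,k)$, it is shown in Appendix~\ref{applp} that
\begin{gather}
\sum_{j\leq k}4^{-j}m_{j,k}^2\lesssim D_k\,,\label{square}\\
4^{-k}\int_{B_k}|f|^3\,dx\lesssim\sum_{j\in\Z}2^{-\frac{|j-k|}4}4^{-j}m_{j,\kappa}^3\,.\label{cube}
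\end{gather}

\subsection{Persistence along the scales}

\begin{lemme}\label{persist}
{\sl For~$j\leq k$ we have
\begin{equation}\label{onestep}
m_{j,k}\leq m_{j,k+1}+7\beta_{k+2}\,.
\end{equation}
Let~$A\geq0$ and~$m=m_{j,k}$. Assume that~$m\geq28A$, and that~$\beta_{k+2}+\dots+\beta_{k+n+1}\leq A+\e n$ for all integers~$1\leq n\leq m/(28\e)$. Then~$m_{j,k+n}\geq m/2$ for~$0\leq n\leq m/(28\e)$, and
\begin{equation}\label{gain}
m_{j,k}^3\leq112\,\e\sum_{0\leq n\leq m/(28\e)}m_{j,k+n}^2\,.
\end{equation}}
\end{lemme}

\begin{proof}
If~$h$ is cylindrical in the direction~$e$, then
\begin{equation}\label{mono}
\frac1R\int_{B(0,R)}h^2\,dx=2\int_{e^\perp}h^2(y)\Big(1-\frac{|y|^2}{R^2}\Big)_+^{\frac12}dy\,,
\end{equation}
which is nondecreasing in~$R$. Let~$g$ be cylindrical. Then~$\delta_jg$ is cylindrical, and
$$
\|\delta_j(f-g)\|_{L^2(B_{k+1})}\leq2\|f-g\|_{L^2(B_{k+2})}\,.
$$
Applying~(\ref{mono}) to~$\delta_jg$, we get
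$$
m_{j,k}\leq m_{j,k+1}+2\big(2^{-\frac k2}+2^{-\frac{k+1}2}\big)\|f-g\|_{L^2(B_{k+2})}\,.
$$
Taking the infimum over~$g$ gives~(\ref{onestep}), since~$2(2+\sqrt2)\leq7$. By iteration,
$$
m_{j,k+n}\geq m-7A-7\e n\geq m/2\quad\hbox{for}\quad0\leq n\leq m/(28\e)\,.
$$
There are at least~$m/(28\e)$ such integers~$n$, and~(\ref{gain}) follows.
\end{proof}

We shall sum these estimates as follows. Let~$\eta\in[0,1/8]$ and~$k_-\in\Z\cup\{-\infty\}$. Then
\begin{equation}\label{sum}
\sum_{k\geq k_-}2^{-\eta k}\sum_{j\in\Z}2^{-\frac{|j-k|}4}4^{-j}\sum_{n\geq0}2^{-\eta n}m_{j,\kappa+n}^2
\lesssim\sum_{k'>k_-}2^{-\eta k'}D_{k'}\,.
\end{equation}
Indeed, put~$k'=\kappa+n$. Then~$k'>\max(j,k)$ and~$k+n\geq k'-1-|j-k|$. So the total coefficient of~$4^{-j}m_{j,k'}^2$ is at most~$2^{-\eta(k'-1)}\sum_k2^{-|j-k|/8}$, and we conclude by~(\ref{square}).

\subsection{End of the proof of the proposition}

Assume that~$\beta_k\leq\e$ for all~$k$. Then~(\ref{gain}) holds for all~$j\leq k$, with~$A=0$. We insert it in~(\ref{cube}), sum over~$k$ in~$\Z$, and use~(\ref{sum}) with~$\eta=0$. This proves~(\ref{hardyeq}), because
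$$
\frac1{|x|^2}\sim\sum_k4^{-k}{\bf1}_{B_k}\andf\sum_kD_k\sim\int\frac{|\nabla f|^2}{|x|}\,dx\,.
$$

Assume now only that~$\beta_k\leq\e$ for~$k\leq k_0+1$, and that~$\|f\|_{L^2}\leq E$. By~(\ref{onestep}),
$$
m_{j,k}\leq2^{1-\frac{k_0}2}E+7\e(k_0-k)\quad\hbox{for}\quad j\leq k\leq k_0\,.
$$
Choose~$k_1<k_0$, depending only on~$k_0$, $E$ and~$\e$, so that the right-hand side is at most~$28\e(k_0-k)$ for~$k\leq k_1+1$. For such~$k$, Lemma~\ref{persist} only involves indices for which~$\beta$ is at most~$\e$. Hence~(\ref{gain}) holds for~$j\leq k\leq k_1+1$.

We now sum~(\ref{cube}) over~$k\leq k_1$. The terms with~$j\leq k_1$ are treated as above. For~$j>k_1$ we have~$m_{j,j+1}\leq2^{1-\frac j2}E$, so these terms contribute a constant. Finally, the integral of~$|f|^3/|x|^2$ outside~$B_{k_1}$ is at most~$4^{-k_1}\|f\|_{L^3}^3$. Proposition~\ref{hardy} is proved.\qed

\subsection{A variant for large defects}

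For~$0<\eta\leq1/8$ and~$\ell>0$, let
$$
\Phi_\ell(x)\eqdefa\ell^{-1}\langle x/\ell\rangle^{-1-\eta}\,.
$$
Uniformly in~$\eta$ and~$\ell$, we have
\begin{equation}\label{weight}
\Phi_\ell\sim\sum_{n\geq0}2^{-\eta n}(2^n\ell)^{-1}{\bf1}_{B(0,2^n\ell)}\,.
\end{equation}

\begin{lemme}\label{variant}
{\sl There are absolute constants~$c_1>0$ and~$C_1$ with the following property. Assume that
\begin{equation}\label{average}
\sum_{k\in I}\beta_k\leq A+\e\,\#I\quad\hbox{for every finite interval~$I$ of~$\Z$}\,.
\end{equation}
Assume also that~$\eta A\leq\e$ and~$\displaystyle\sup_{\ell>0}\int f^2\Phi_\ell\,dx\leq c_1\e^2\eta^{-3}$. Then
$$
\int\frac{|f|^3}{\jx^{2+\eta}}\,dx\leq C_1\,\e\int\frac{|\nabla f|^2}{\jx^{1+\eta}}\,dx+C_{A,\e}\,,
$$
where~$C_{A,\e}$ depends only on~$A$ and~$\e$.}
\end{lemme}

\begin{proof}
We first claim that~$m_{j,k}\leq28\e/\eta$ for all~$j\leq k$. Otherwise~$m_{j,k}\geq28A$, and Lemma~\ref{persist} gives~$m_{j,k+n}\geq14\e/\eta$ for~$0\leq n\leq1/\eta$. By~(\ref{weight}),
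$$
\int f^2\Phi_{2^k}\,dx\gtrsim\sum_{0\leq n\leq1/\eta}m_{j,k+n}^2\gtrsim\e^2\eta^{-3}\,.
$$
This is a contradiction if~$c_1$ is small enough.

Thus~$2^{-\eta n}\geq1/2$ in the sum in~(\ref{gain}). Distinguishing whether or not~$m_{j,k}\geq28A$, we obtain
$$
m_{j,k}^3\leq224\,\e\sum_{n\geq0}2^{-\eta n}m_{j,k+n}^2+\min(m_{j,k},28A)^3\,.
$$
We insert this in~(\ref{cube}), multiply by~$2^{-\eta k}$ and sum over~$k\geq0$. The first term is handled by~(\ref{sum}).

For the second, choose an integer~$N\geq0$ such that~$A2^{-N/4}\leq\e$. We treat~$j\leq k-N$ by~(\ref{square}), and bound the minimum by~$28A$ for~$j>k-N$. This gives
$$
\sum_j2^{-\frac{|j-k|}4}4^{-j}\min(m_{j,\kappa},28A)^3\lesssim\e D_{k+1}+A^34^{N-k}\,.
$$
The lemma follows, since~$\jx^{-2-\eta}\lesssim\sum_{k\geq0}2^{-(2+\eta)k}{\bf1}_{B_k}$ and
$$
\sum_{k\geq0}2^{-\eta k}D_k\lesssim\int\frac{|\nabla f|^2}{\jx^{1+\eta}}\,dx\,.\qedhere
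$$
\end{proof}

\section{Proof of Theorem~\ref{local}}\label{seclocal}

We begin with four facts which will also serve in the next section. First, for a smooth weight~$\Phi$ which is bounded together with its derivatives,
\begin{equation}\label{energy}
\frac d{dt}\int|u|^2\Phi\,dx+2\int|\nabla u|^2\Phi\,dx
=\int|u|^2\Delta\Phi\,dx+\int(|u|^2+2p)\,u\cdot\nabla\Phi\,dx\,.
\end{equation}
Second, the weights~$w=|x|^{-2}$ and~$w=\jx^{-2-\eta}$ belong to the Muckenhoupt class~$A_{3/2}$, uniformly for~$0\leq\eta\leq1/8$. The Riesz transforms are therefore bounded on~$L^{3/2}(w\,dx)$ (see~\cite[Chapter~V]{stein}), and H\"older's inequality gives
\begin{equation}\label{pressure}
\int(|u|^2+2|p|)\,|u|\,w\,dx\lesssim\int|u|^3w\,dx\,.
\end{equation}
Third, the function~$f\eqdefa(|u|-\lambda)_+$ satisfies
\begin{equation}\label{trunc}
f\leq|u|\,,\quad|\nabla f|\leq|\nabla u|\andf|u|^3\leq8f^3+2\lambda|u|^2\,.
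\end{equation}
Fourth, let~$\Psi$ be in~$\cB_L$ with~$\Psi(0)=0$. Replacing~$f$ by~$f\circ\Psi$ changes each integral in Proposition~\ref{hardy} and Lemma~\ref{variant} by a factor bounded above and below in terms of~$L$.

\medskip

We may assume that~$x_0=0$. Set
$$
X(t)\eqdefa\int\frac{|u(t)|^2}{|x|}\,dx\andf D(t)\eqdefa\int\frac{|\nabla u(t)|^2}{|x|}\,dx\,.
$$
We apply~(\ref{energy}) to the superharmonic weight~$(\ell^2+|x|^2)^{-\frac12}$, integrate in time, and let~$\ell$ tend to~$0$. By~(\ref{pressure}),
$$
X(t)+2\int_0^tD\,dt'\leq X(0)+C\int_0^t\!\!\int\frac{|u|^3}{|x|^2}\,dx\,dt'\,.
$$
As~$\dive(x/|x|^2)=|x|^{-2}$, we have~$\int|u|^2|x|^{-2}dx\leq2\sqrt{XD}$. Then~(\ref{trunc}) and Proposition~\ref{hardy}, applied to~$f\circ\Psi_t$, give
$$
\int\frac{|u|^3}{|x|^2}\,dx\leq C_L\e_LD+4\lambda\sqrt{XD}+C'(1+\|u\|_{L^3}^3)\,.
$$
Here~$C_L$ depends only on~$L$, and~$C'$ is independent of time. Choose~$\e_L$ so that~$CC_L\e_L\leq1/2$. We obtain
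$$
X(t)+\int_0^tD\,dt'\leq X(0)+C''\int_0^t\big(\lambda^2X+1+\|u\|_{L^3}^3\big)\,dt'\,.
$$
By the energy identity, $\|u\|_{L^3}^3$ is integrable on~$[0,T]$. Gronwall's lemma then shows that~$D$ is integrable on~$[0,T]$. Hence
$$
\frac1r\int_{Q_r(T,0)}|\nabla u|^2\,dx\,dt\leq\int_{T-r^2}^TD\,dt\longrightarrow0\quad\hbox{as}\quad r\to0\,.
$$
The criterion~(R3) of Appendix~\ref{appsuitable} concludes the proof.\qed

\section{Proof of Theorem~\ref{main}}\label{secmain}

The proof has three parts. We first prove Proposition~\ref{typeI}, which places the solution in a compact class. We then show that an ancient solution of this class whose speed satisfies~(\ref{hyp}) with~$\lambda=0$ must vanish. A rescaling argument ends the proof. In this section the constants may depend on~$L$.

Let~$\cF$ be the set of functions~$f$ in~$L^2_{\rm loc}$ such that~$J_q(f\circ\Psi)\leq K$ for some~$\Psi$ in~$\cB_L$. It is invariant under translations and under~$f\mapsto\mu f(\mu\,\cdot)$. As~$J_q$ is translation invariant, we may always assume that~$\Psi(0)=0$. We shall also use that
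\begin{equation}\label{inclusion}
B(x,r)\subset B(y,s)\ \Longrightarrow\ \beta_f(x,r)\leq(s/r)^{\frac12}\beta_f(y,s)\,.
\end{equation}

\subsection{The scale invariant energy estimate: proof of Proposition~\ref{typeI}}

By translation, it is enough to bound the scaled energy on balls centered at~$0$.

Let~$h$ satisfy~$J_q(h)\leq K$. We average~(\ref{inclusion}) over~$y\in B_k$ and~$s\in[2^{k+1},2^{k+2}]$, and sum over~$k$. This gives~$\sum_k\beta_h(0,2^k)^q\leq C_qK^q$. Since~$\beta\leq\e+\e^{1-q}\beta^q$, the function~$h$ satisfies~(\ref{average}) with
$$
A\eqdefa C_q\,\e^{1-q}K^q\,.
$$
We shall fix~$\e$ in terms of~$L$, and then~$\eta\leq\min(1/8,\e/A)$. Set
$$
X_\ell(t)\eqdefa\int|u(t)|^2\Phi_\ell\,dx\andf Z(t)\eqdefa\eta\sup_{\ell>0}X_\ell(t)\,.
$$
By~(\ref{weight}),
\begin{equation}\label{ZM}
Z(0)\leq C\cM(u_0)\andf\frac1r\int_{B(0,r)}|u(t)|^2\,dx\leq\frac2\eta\,Z(t)\,.
\end{equation}

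As~$\Phi_\ell\leq1/|x|$, the functions~$X_\ell$ are locally Lipschitz on~$[0,T[$, uniformly in~$\ell$. So~$Z$ is locally Lipschitz. The supremum is attained, because~$X_\ell(t)$ tends to~$0$ when~$\ell$ tends to~$0$ or to infinity.

Let~$t$ be a time at which~$Z$ is differentiable and~(\ref{hyp}) holds, and let~$\ell$ be a maximizer. Then~$Z'(t)=\eta X_\ell'(t)$. We claim that there are positive constants~$Z_1$, $c_2$ and~$C_2$, depending only on~$q$, $K$ and~$L$, such that
\begin{equation}\label{window}
Z_1\leq Z(t)\leq c_2\eta^{-2}\ \Longrightarrow\ Z'(t)\leq C_2\lambda(t)^2Z(t)\,.
\end{equation}

This statement is scale invariant, so we may assume that~$\ell=1$. Write~$X=X_1(t)$ and
$$
D\eqdefa\int\frac{|\nabla u|^2}{\jx^{1+\eta}}\,dx\,,\quad
\cC\eqdefa\int\frac{|u|^3}{\jx^{2+\eta}}\,dx\,,\quad
Y\eqdefa\int\frac{|u|^2}{\jx^{3+\eta}}\,dx\,.
$$
H\"older's inequality gives~$Y^{\frac32}\lesssim\cC$. Moreover~$|\nabla\Phi_1|\leq2\jx^{-2-\eta}$ and~$\Delta\Phi_1\leq\jx^{-3-\eta}$. Hence~(\ref{energy}) and~(\ref{pressure}) imply that
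\begin{equation}\label{step1}
X_1'+2D+Y^{\frac32}\leq C(\cC+1)\,.
\end{equation}
Next, $\dive(x\jx^{-2-\eta})\geq\frac12\jx^{-2-\eta}$, so that~$\int|u|^2\jx^{-2-\eta}dx\leq4\sqrt{XD}$.

Take~$c_2=c\,\e^2$, with~$c$ small enough in terms of~$L$. The upper bound on~$Z(t)$ in~(\ref{window}) then allows us to apply Lemma~\ref{variant} to~$(|u|-\lambda)_+\circ\Psi_t$. With~(\ref{trunc}), this gives
$$
\cC\leq C\e D+C\,C_{A,\e}+8\lambda\sqrt{XD}\,.
$$
We insert this in~(\ref{step1}), and fix~$\e$ so small that the terms in~$D$ are absorbed. We get
\begin{equation}\label{step2}
X_1'+Y^{\frac32}\leq C_3+C_2\lambda^2X\,,
\end{equation}
where~$C_2$ and~$C_3$ do not depend on~$\eta$.

Finally we use that~$\ell=1$ is a maximizer. We have
$$
\partial_\ell\Phi_\ell{}_{|\ell=1}=\eta\Phi_1-(1+\eta)\jx^{-3-\eta}\,,
$$
so that~$(1+\eta)Y=\eta X=Z(t)$. Thus~(\ref{step2}) implies~(\ref{window}) with~$Z_1\eqdefa2C_3^{2/3}$.

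\smallskip

Now choose~$\eta$ so small that
$$
\max\big(Z_1,C\cM(u_0)\big)\exp\big(C_2\|\lambda\|_{L^2}^2\big)<c_2\eta^{-2}\,.
$$
Suppose that~$Z$ reaches~$c_2\eta^{-2}$, for the first time at~$t_2$. Let~$t_1$ be the last time before~$t_2$ at which~$Z=\max(Z_1,Z(0))$. Integrating~(\ref{window}) on~$[t_1,t_2]$ contradicts the choice of~$\eta$. So~$Z<c_2\eta^{-2}$ on~$[0,T[$, and the proposition follows from~(\ref{ZM}).\qed

\subsection{A compact class of solutions}

Let~$(v,\pi)$ be a suitable solution, in the sense of Appendix~\ref{appsuitable}. For a cylinder~$Q_r(t,x)=I\times B$, let~$\pi_B$ be the mean value of~$\pi$ on~$B$, and consider the bound
\begin{equation}\label{class}
\frac1r\|v\|^2_{L^\infty(I;L^2(B))}+\frac1r\int_{I\times B}|\nabla v|^2+\frac1{r^2}\int_{I\times B}|\pi-\pi_B|^{\frac32}\leq M\,.
\end{equation}
We denote by~$\cS_M$ the set of suitable solutions on~$]-\infty,0[\,\times\R^3$ which satisfy~(\ref{class}) on every cylinder with~$t\leq0$.

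The next two lemmas are classical (see~\cite{seregin}). We include the short proofs.

\begin{lemme}\label{inclass}
{\sl Let~$u$ be a regular solution on~$[0,T[$ with~$\cM(u(t))\leq M_0$. Then~{\rm(\ref{class})} holds whenever~$r^2\leq t<T$, with~$M$ depending only on~$M_0$.}
\end{lemme}

\begin{proof}
We may take~$r=1$. Let~$E\eqdefa\sup_x\int_{I\times B(x,1)}|\nabla u|^2$, which is finite. By the Gagliardo-Nirenberg inequality and a covering, the integral of~$|u|^3$ on~$I\times B(x,4)$ is at most~$C(1+E^{\frac34})$.

Split the pressure into the contributions of~$u\otimes u$ inside and outside~$B(x,4)$. The first is estimated by the Calder\'on-Zygmund theorem. The gradient of the second is bounded on~$B(x,2)$ by
$$
C\int_{|y-x|\geq4}\frac{|u(y)|^2}{|y-x|^4}\,dy\lesssim M_0\,.
$$
So the integral of~$|p-p_{B(x,2)}|^{\frac32}$ on~$I\times B(x,2)$ is also at most~$C(1+E^{\frac34})$. Identity~(\ref{energy}) with a cut-off function now gives~$E\leq C(1+E^{\frac34})$, and the lemma follows.
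\end{proof}

\begin{lemme}\label{epsreg}
{\sl There are positive~$\delta$, $\theta$ and~$(c_k)_{k\geq0}$, depending only on~$M$, with the following property. Let~$v$ be a suitable solution satisfying~{\rm(\ref{class})} on~$Q_r=Q_r(t,x)$, with~$r^{-2}\int_{Q_r}|v|^3\leq\delta$. Then on the closure of~$Q_{\theta r}$, the derivatives~$\nabla^kv$ are continuous and~$|\nabla^kv|\leq c_kr^{-k-1}$.}
\end{lemme}

\begin{proof}
Take~$r=1$. The pressure is the sum of a Calder\'on-Zygmund transform of~$v\otimes v\,{\bf1}_{B(x,1)}$ and of a harmonic function. For~$\rho\leq1/2$, this gives
$$
\rho^{-2}\int_{Q_\rho}\big(|v|^3+|\pi-\pi_{B(x,\rho)}|^{\frac32}\big)\lesssim\rho^{-2}\delta+\rho^{\frac52}M\,.
$$
We choose~$\rho$ and then~$\delta$ small, and apply~(R2) with~$\theta=\rho/2$.
\end{proof}

Consider a sequence of solutions satisfying~(\ref{class}) on time intervals which exhaust~$]-\infty,0[$. By~(R1), and after subtracting functions of time from the pressures, a subsequence converges to an element of~$\cS_M$. The convergence holds in~$L^3_{\rm loc}(]-\infty,0]\times\R^3)$, and in the sense of distributions at time~$0$. We may also assume that it holds in~$L^2_{\rm loc}(\R^3)$ at almost every time.

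We also need to pass to the limit in the numbers~$\beta$.

\begin{lemme}\label{limits}
{\sl
{\rm(i)} Any sequence~$(\Psi_n)$ of~$\cB_L$ with~$\Psi_n(0)=0$ has a subsequence converging locally uniformly to some~$\Psi$ in~$\cB_L$. Along it, if~$O$ is open and~$f_n\to f$ in~$L^2_{\rm loc}(O)$, then
$$
\beta_{f_n\circ\Psi_n}(x,r)\longrightarrow\beta_{f\circ\Psi}(x,r)\quad\hbox{whenever}\quad\Psi(\overline B(x,r))\subset O\,.
$$
In particular~$\cF$ is closed in~$L^2_{\rm loc}(\R^3)$.

{\rm(ii)} Let~$H$ be~$\R^3$ or an open half-space. Assume that~$\beta_f(x,r)=0$ for almost every~$(x,r)$ such that~$\overline B(x,r)\subset H$. Then~$\partial_ef=0$ in~$H$ for some unit vector~$e$.}
\end{lemme}

\begin{proof}
(i) Apply Ascoli's theorem to~$\Psi_n$ and~$\Psi_n^{-1}$. The Jacobians are bounded from below. Approximating~$f$ by continuous functions, we see that~$f_n\circ\Psi_n\to f\circ\Psi$ in~$L^2(B(x,r))$. The distance to a fixed set is continuous, so the numbers~$\beta$ converge. The last assertion follows from Fatou's lemma.

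(ii) By~(\ref{inclusion}), $\beta_f$ vanishes on every ball with closure in~$H$. On such a ball, $f$ is a limit of cylindrical functions, whose directions converge along a subsequence. So~$\partial_ef=0$ in the ball for some~$e$. We exhaust~$H$ by an increasing sequence of such balls, and extract a convergent subsequence of directions once more.
\end{proof}

\subsection{A Liouville theorem}\label{secliouville}

We begin with the case of an exactly cylindrical speed.

\begin{lemme}\label{exact}
{\sl Let~$v$ be in~$\cS_M$. Assume that for almost every~$t$, the function~$g_t=|v(t)|\circ\Psi_t$ is cylindrical for some~$\Psi_t$ in~$\cB_L$. Then~$v=0$.}
\end{lemme}

\begin{proof}
We may assume that~$\Psi_t(0)=0$. With~$R$ running over the integers, define
$$
N(t)\eqdefa\liminf_{R\to\infty}\frac1R\int_{B(0,R)}|v(t)|^2\,dx\andf
G(t)\eqdefa\liminf_{R\to\infty}\frac1R\int_{B(0,R)}|\nabla v(t)|^2\,dx\,.
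$$
Let~$P_t$ be the plane orthogonal to the direction of~$g_t$. By~(\ref{mono}) and a change of variables,
\begin{equation}\label{planar}
\|g_t\|_{L^2(P_t)}^2\lesssim N(t)\leq M\andf\|\nabla g_t\|_{L^2(P_t)}^2\lesssim G(t)\,.
\end{equation}

We write the local energy inequality between times~$s<t$ with the weight~$R^{-1}\chi(x/R)$, where~$\chi$ is smooth and~${\bf1}_{B(0,1)}\leq\chi\leq{\bf1}_{B(0,2)}$. For fixed~$s$ and large~$R$, the Gagliardo-Nirenberg inequality and~(\ref{class}) give
$$
\int_s^0\!\!\int_{B(0,2R)}|v|^3\lesssim(MR)^{\frac32}|s|^{\frac14}+M^{\frac32}|s|\,.
$$
So the transport term is~$O(R^{-\frac12})$. The pressure term is~$O\big(R^{-2}(R^2)^{\frac23}(R^{\frac32})^{\frac13}\big)=O(R^{-\frac16})$. The term containing~$\Delta\chi$ is~$O(R^{-2})$. By Fatou's lemma, for almost every~$s<t$,
\begin{equation}\label{2denergy}
N(t)+\int_s^tG\,dt'\leq2\cM(v(s))\leq2M\,.
\end{equation}
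Hence~$G$ is integrable on~$]-\infty,0[$.

In the plane, $\|g\|_{L^3}^3\lesssim\|g\|_{L^2}^2\|\nabla g\|_{L^2}$. With~(\ref{planar}), we infer that for all~$x$ and~$R$,
$$
\frac1{R^2}\int_{Q_R(t_0,x)}|v|^3\lesssim\frac MR\int_{t_0-R^2}^{t_0}G^{\frac12}dt\leq M\Big(\int_{-\infty}^{t_0}G\,dt\Big)^{\frac12}.
$$
The left-hand side is thus at most~$\delta$ if~$t_0$ is negative enough. Letting~$R$ tend to infinity in Lemma~\ref{epsreg}, we find that~$v=0$ for~$t\leq t_0$. Then~(\ref{2denergy}) gives~$N=0$ almost everywhere, and~$v=0$ by~(\ref{planar}).
\end{proof}

\begin{prop}\label{liouville}
{\sl Let~$v$ be in~$\cS_M$. If~$|v(t)|$ belongs to~$\cF$ for almost every~$t$, then~$v=0$.}
\end{prop}

\begin{proof}
{\it Step 1: decay at infinity.} We claim that any such~$v$ satisfies
\begin{equation}\label{decay}
\forall r>0\,,\quad\lim_{|x|\to\infty}\int_{Q_r(0,x)}|v|^3=0\,.
\end{equation}
Let~$|x_n|\to\infty$, and let~$w\in\cS_M$ be a limit of~$v(\cdot,x_n+\cdot)$. Fix a time~$t$ at which the convergence holds in~$L^2_{\rm loc}$ and~$J_q(|v(t)|\circ\Psi)\leq K$ for some~$\Psi$ in~$\cB_L$. Put~$y_n=\Psi^{-1}(x_n)$ and~$\Psi_n=\Psi(y_n+\cdot)-x_n$. Then
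$$
|v(t,x_n+\cdot)|\circ\Psi_n=(|v(t)|\circ\Psi)(y_n+\cdot)\,.
$$
As~$|y_n|\to\infty$, the integral of~$\beta^q$ for this function, over any compact set of pairs~$(x,r)$, tends to~$0$. By Lemma~\ref{limits} and Fatou's lemma, $|w(t)|\circ\Psi_\infty$ is cylindrical for some~$\Psi_\infty$ in~$\cB_L$. Lemma~\ref{exact} gives~$w=0$, which proves~(\ref{decay}).

By Lemma~\ref{epsreg} with~$r$ large, (\ref{decay}) has the following consequence. For each~$S>0$, the spatial derivatives of~$v$ are bounded and continuous on~$[-S,0]\times\{|x|\geq R_S\}$ for some~$R_S$. Moreover~$v(0,x)$ tends to~$0$ at infinity.

\smallskip

{\it Step 2: the final value of a large scale limit.} Let~$R_n\to\infty$ and~$v_n(t,x)\eqdefa R_nv(R_n^2t,R_nx)$. Let~$w\in\cS_M$ be a limit of~$(v_n)$. By Lemma~\ref{limits}, $|w(t)|$ belongs to~$\cF$ for almost every~$t$, so Step~1 applies to~$w$. We claim that~$w(0)$ vanishes outside a ball.

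Choose~$R$ such that~$\int_{Q_1(0,x)}|w|^3\leq\delta/2$ for all~$x$ in~$\Omega\eqdefa\{|x|>R\}$. Let~$O$ be the open set of points near which~$v$ is continuous up to time~$0$. We apply Lemma~\ref{epsreg} to~$v_n$. It shows that each compact subset of~$\Omega$ lies in~$R_n^{-1}O$ for large~$n$, and that~$v_n(0)\to w(0)$ uniformly on it.

Take times~$t_m\to0$ and maps~$\Psi_m$ in~$\cB_L$, fixing~$0$, such that~$J_q(|v(t_m)|\circ\Psi_m)\leq K$. We may assume that~$\Psi_m\to\Psi$, and that~$\Psi^n\eqdefa R_n^{-1}\Psi(R_n\cdot)\to\Psi^\infty$. Let
$$
b\eqdefa\liminf_{m\to\infty}\beta_{|v(t_m)|\circ\Psi_m}\,.
$$
By Fatou's lemma, $b^q$ is integrable for the measure~$r^{-4}dx\,dr$. By Lemma~\ref{limits}, $b(x,r)=\beta_{|v(0)|\circ\Psi}(x,r)$ whenever~$\Psi(\overline B(x,r))\subset O$.

Let~$\cK$ be a compact set of pairs~$(x,r)$ such that~$\Psi^\infty(\overline B(x,r))\subset\Omega$. For large~$n$, scaling gives
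$$
\int_\cK\beta_{|v_n(0)|\circ\Psi^n}^q\,\frac{dx\,dr}{r^4}=\int_{R_n\cK}b^q\,\frac{dx\,dr}{r^4}\,\cdotp
$$
The right-hand side tends to~$0$. So the function~$h\eqdefa|w(0)|\circ\Psi^\infty$ satisfies~$\beta_h=0$ almost everywhere on~$\cK$.

Let~$H$ be an open half-space disjoint from~$\overline B(0,LR)$. By Lemma~\ref{limits}, $\partial_eh=0$ in~$H$ for some~$e$. From each point of~$H$, one of the two half-lines of direction~$\pm e$ stays in~$H$. As~$h$ is continuous there and tends to~$0$ at infinity, it vanishes in~$H$. Hence~$w(0)=0$ outside~$\overline B(0,L^2R)$.

\smallskip

{\it Step 3: the large scale limit vanishes.} We follow~\cite{ess}. Fix~$S>0$ and let~$\omega\eqdefa\curl w$. By Steps~1 and~2, there is a half-space~$H$ such that~$\omega(0)=0$ in~$H$ and, on~$]-S,0[\,\times H$, the vorticity is bounded and satisfies
\begin{equation}\label{vort}
|\partial_t\omega-\Delta\omega|\leq C(|\omega|+|\nabla\omega|)\,.
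\end{equation}
By~(R4), $\omega=0$ on~$]-S,0[\,\times H$.

By~(R3) and Step~1, almost every~$t$ in~$]-S,0[$ has a neighborhood~$I$ such that~$w$ is bounded on~$I\times\R^3$. By Lemma~\ref{epsreg}, its spatial derivatives are then locally bounded there, so~(\ref{vort}) holds locally. By~(R5), $\omega(t)=0$ in~$\R^3$. Thus~$w(t)$ is harmonic with~$\cM(w(t))\leq M$, which forces~$w(t)=0$. As~$S$ is arbitrary, $w=0$.

\smallskip

{\it Step 4.} Every large scale limit of~$v$ vanishes, so~$R^{-2}\int_{Q_R(0,0)}|v|^3$ tends to~$0$ as~$R\to\infty$. Lemma~\ref{epsreg} gives~$|v|\leq c_0/R$ on~$Q_{\theta R}(0,0)$ for all large~$R$. Hence~$v=0$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}

It is enough to prove the bound on~$t^{\frac12}\|u(t)\|_{L^\infty}$. Suppose that it fails. Then there are solutions~$u_n$ and thresholds~$\lambda_n$, satisfying the assumptions with uniform bounds, and points~$(t_n,x_n)$ such that
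$$
t_n^{\frac12}|u_n(t_n,x_n)|\longrightarrow\infty\,.
$$
By Proposition~\ref{typeI} and Lemma~\ref{inclass}, the~$u_n$ satisfy~(\ref{class}) with a common~$M$. By Lemma~\ref{epsreg},
\begin{equation}\label{nontrivial}
\frac1{r^2}\int_{Q_r(t_n,x_n)}|u_n|^3>\delta\quad\hbox{whenever}\quad\frac{c_0}{|u_n(t_n,x_n)|}<r\leq t_n^{\frac12}\,.
\end{equation}

The ratio of the endpoints of this range of~$r$ tends to infinity. So for some integers~$N_n\to\infty$, the range contains~$N_n$ disjoint intervals of the form~$]r/N_n,N_nr[$. For one of them, say with~$r=r_n$,
$$
\int_{t_n-N_n^2r_n^2}^{t_n-r_n^2/N_n^2}\lambda_n^2\,dt\leq\frac{\|\lambda_n\|_{L^2}^2}{N_n}\,\cdotp
$$
Define
$$
v_n(t,x)\eqdefa r_nu_n(t_n+r_n^2t,x_n+r_nx)\andf\widetilde\lambda_n(t)\eqdefa r_n\lambda_n(t_n+r_n^2t)\,.
$$
Up to an extraction, $v_n$ converges to some~$v$ in~$\cS_M$, and~$\widetilde\lambda_n(t)\to0$ for almost every~$t<0$. For almost every~$t$, the functions~$(|v_n(t)|-\widetilde\lambda_n(t))_+$ belong to~$\cF$ and converge to~$|v(t)|$ in~$L^2_{\rm loc}$. As~$\cF$ is closed, Proposition~\ref{liouville} gives~$v=0$.

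But~(\ref{nontrivial}) implies that~$\int_{Q_1(0,0)}|v|^3\geq\delta$. This contradiction proves Theorem~\ref{main}.\qed

\section{Comparison with classical norms: proofs of Proposition~\ref{embed} and Theorem~\ref{example}}\label{secexample}

\subsection{Proof of Proposition~\ref{embed}}

We may take~$e=e_3$. On~$B(x,r)$, compare~$f$ with the cylindrical function
$$
g(y)=\frac1{2r}\int_{x_3-r}^{x_3+r}f(y_1,y_2,z)\,dz\,.
$$
The Cauchy-Schwarz inequality and Fubini's theorem give
$$
\int_{\R^3}\beta_f(x,r)^2\,dx\lesssim r\int_{|h|\leq2r}\|f(\cdot+he_3)-f\|_{L^2}^2\,dh\,.
$$
Integrating against~$r^{-4}dr$, we find
$$
J_2(f)^2\lesssim\int_\R\|f(\cdot+he_3)-f\|_{L^2}^2\,\frac{dh}{h^2}\sim\|f\|_{\dot H^{1/2}_{e_3}}^2\,.
$$

For the second inequality, take~$g=0$, and let~$F$ be the Hardy-Littlewood maximal function of~$f^2$. Then~$\beta_f(x,r)^2\lesssim\min\big(r^2F(x),\|f\|_{L^3}^2\big)$. For~$q>3$, it follows that
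$$
\int_0^\infty\beta_f(x,r)^q\,\frac{dr}{r^4}\leq C_q\|f\|_{L^3}^{q-3}F(x)^{\frac32}\,.
$$
The maximal theorem in~$L^{\frac32}$ concludes the proof.\qed

\subsection{Proof of Theorem~\ref{example}}

We prescribe the speed by adjusting the swirl, a device due to V. Scheffer~\cite{scheffer}. Let~$(\rho,\vartheta,x_3)$ be the cylindrical coordinates. Take a nonzero smooth function~$\psi(\rho,x_3)$, compactly supported in~$\{1<\rho<2,\ |x_3|<1\}$. Set
$$
V\eqdefa\curl(\psi e_\vartheta)=V^\rho e_\rho+V^3e_3\,.
$$
Neither~$V^\rho$ nor~$V^3$ vanishes identically. Let~$F\geq0$ be smooth and compactly supported in~$]0,\infty[$, with~$F>\max|V|$ on~$[1,2]$.

There are smooth, compactly supported functions~$\chi_n$ from~$\R$ to~$[0,1]$, equal to~$1$ on~$[-n,n]$, such that~$\|\chi_n\|_{\dot H^{1/2}(\R)}\leq n^{-2}$. Indeed the average of~$N$ successive dyadic dilates of a fixed cut-off function has norm~$O(N^{-\frac12})$, and the norm is invariant under dilations. Define
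$$
a_n\eqdefa n\Big(V+\big(\chi_n(x_3)^2F(\rho)^2-|V|^2\big)^{\frac12}e_\vartheta\Big)\,.
$$
This vector field is smooth, compactly supported and divergence free. Its speed is~$n\chi_nF$, so that~$\||a_n|\|_{\dot H^{1/2}_{e_3}}\lesssim1/n$.

The fields~$a_n/n$ are uniformly bounded. For~$|x_3|\leq n$ they coincide with
$$
U\eqdefa V+(F^2-|V|^2)^{\frac12}e_\vartheta\,.
$$
Suppose that the second assertion of the theorem fails. Extracting convergent directions and passing to the limit, we find unit vectors~$e$ and~$e'$ such that~$e^\Delta\partial_e(e'\cdot U)=0$. Thus~$e'\cdot U$ is invariant in the direction~$e$.

The field~$U$ is supported in a vertical cylinder, and equals~$Fe_\vartheta$ for~$|x_3|\geq1$. If~$e=\pm e_3$, then~$e'\cdot U=e'\cdot Fe_\vartheta$ everywhere. Otherwise~$e'\cdot U=0$, and then also~$e'\cdot Fe_\vartheta=0$. In both cases
$$
e_3'V^3+(e'\cdot e_\rho)V^\rho+(e'\cdot e_\vartheta)\big((F^2-|V|^2)^{\frac12}-F\big)=0\,.
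$$
If~$e'$ is vertical, this gives~$V^3=0$. If not, the functions~$1$, $e'\cdot e_\rho$ and~$e'\cdot e_\vartheta$ of~$\vartheta$ are linearly independent, so~$V^\rho=0$. Both conclusions are false, and the theorem is proved.\qed

\appendix

\section{A Littlewood-Paley toolbox with compactly supported kernels}\label{applp}

Let~$\phi$ be smooth, even, nonnegative, supported in~$B(0,1/2)$ and of integral~$1$. For any function~$a$, write~$a_j\eqdefa2^{-3j}a(2^{-j}\cdot)$. We set
$$
\delta_jf\eqdefa(\phi_j-\phi_{j+1})*f\andf\widetilde\phi_j\eqdefa\phi_j+\phi_{j+1}\,.
$$
Both kernels are supported in~$B_j$. As~$\widetilde\phi_j*(\phi_j-\phi_{j+1})=\phi_j*\phi_j-\phi_{j+1}*\phi_{j+1}$, any~$f$ in~$H^1$ satisfies
\begin{equation}\label{decomp}
f=\sum_{j\in\Z}\widetilde\phi_j*\delta_jf\quad\hbox{in}\quad L^3\,.
\end{equation}

\noindent{\it Proof of~{\rm(\ref{square})}.} We have~$\phi_0-\phi_1=\dive\Theta$, where~$\Theta(x)\eqdefa\int_1^2s^{-4}x\,\phi(x/s)\,ds$ is odd and supported in~$B_0$. For~$j\leq k$, it follows that on~$B_k$,
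$$
2^{-j}\delta_jf=\sum_{i=1}^3\Theta^i_j*({\bf1}_{B_{k+1}}\partial_if)\,.
$$
As~$\widehat\Theta(0)=0$, the sum~$\sum_j|\widehat\Theta(2^j\xi)|^2$ is bounded. Plancherel's theorem gives~(\ref{square}).\qed

\smallskip

\noindent{\it Proof of~{\rm(\ref{cube})}.} For~$j\leq k$, Young's inequality gives
$$
\|\widetilde\phi_j*\delta_jf\|_{L^3(B_k)}\leq\|\widetilde\phi_j\|_{L^{6/5}}\|\delta_jf\|_{L^2(B_{k+1})}\lesssim2^{\frac{k-j}2}m_{j,k+1}\,.
$$
For~$j>k$, the Cauchy-Schwarz inequality gives
$$
\|\widetilde\phi_j*\delta_jf\|_{L^3(B_k)}\lesssim2^k\|\widetilde\phi_j\|_{L^2}\|\delta_jf\|_{L^2(B_{j+1})}\lesssim2^{k-j}m_{j,j+1}\,.
$$
By~(\ref{decomp}), we infer that
$$
2^{-\frac{2k}3}\|f\|_{L^3(B_k)}\lesssim\sum_j2^{-\frac{|j-k|}6}2^{-\frac{2j}3}m_{j,\kappa}\,.
$$
Taking the cube and using H\"older's inequality, we obtain~(\ref{cube}).\qed

\section{Known results on suitable solutions}\label{appsuitable}

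A pair~$(v,\pi)$ is a suitable solution on a cylinder if the following holds. The field~$v$ belongs to~$L^\infty(L^2)\cap L^2(H^1)$, the pressure belongs to~$L^{\frac32}$, and the equations are satisfied in the sense of distributions. Moreover the time integral of~(\ref{energy}) holds as an inequality, for nonnegative, compactly supported weights which may depend on time. On~$]-\infty,0[\,\times\R^3$, we require this on each cylinder. We always take the representative which is weakly continuous in time.

\smallskip

\noindent(R1) {\it Compactness}~\cite{lin}. A sequence of suitable solutions bounded in the above spaces has a subsequence converging to a suitable solution. The convergence is strong in~$L^3$ on smaller cylinders with the same top. As the equation bounds~$\partial_tv$ in~$L^{\frac32}(W^{-1,\frac32})$, it also holds in the sense of distributions at every fixed time.

\smallskip

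\noindent(R2) {\it Regularity from one scale}~\cite{ckn,lin}, \cite[Lemma~2.2]{ess}. Assume that~$\int_{Q_1}(|v|^3+|\pi|^{\frac32})$ is less than an absolute constant. Then each~$\nabla^kv$ is continuous on~$\overline Q_{1/2}$, and bounded there by a constant depending only on~$k$.

\smallskip

\noindent(R3) {\it Partial regularity}~\cite{ckn,lin,ls}. If~$r^{-1}\int_{Q_r(t,x)}|\nabla v|^2$ tends to~$0$ with~$r$, then~$v$ is bounded on some~$Q_r(t,x)$. The interior points near which~$v$ is unbounded form a set of one dimensional parabolic Hausdorff measure zero. In particular its projection on the time axis has measure zero.

\smallskip

In the last two statements, $\omega$ satisfies~(\ref{vort}), and~$\omega$, $\partial_t\omega$, $\nabla\omega$, $\nabla^2\omega$ are square integrable on bounded sets.

\smallskip

\noindent(R4) {\it Backward uniqueness}~\cite[Theorem~5.1]{ess}. Let~$H$ be a half-space. If~$\omega$ is bounded on~$]-S,0[\,\times H$ and vanishes at time~$0$, then it vanishes on~$]-S,0[\,\times H$.

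\smallskip

\noindent(R5) {\it Unique continuation}~\cite[Theorem~4.1]{ess}. If~$\omega$ is defined on~$]t-\tau,t]\times B(x,R)$ and vanishes to infinite order at~$(t,x)$, then~$\omega(t)=0$ on~$B(x,R)$.

\end{document}
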